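\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Wave fronts and non-formal quantization of Lagrangian subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich conjectured that a Lagrangian subvariety $L$ with $H_1(L,\mathbb{Z})=0$ is quantized by a unique and rigid holonomic $\cD$-module. The existence part was recently disproved. We show that uniqueness and rigidity fail as well, and we find a true version of the conjecture. If the sheets of $L\subset T^*\C^n$ stay apart at infinity, a quantization is unique and rigid, and it exists if and only if the conormal variety of the wave front of $L$ is, up to the zero section, the characteristic cycle of a perverse sheaf.
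\end{abstract}

\maketitle

When a Poisson action is quantized up to homotopy as in \cite{S}, a group element $g$ gives rise to a bimodule $A_g$ over the quantized algebra. This bimodule is a quantization of the graph of $g$. It is formal in $\hbar$, and one would like to know when it is possible to set $\hbar=1$. For a polynomial Poisson map of a symplectic vector space the graph is a Lagrangian affine space and the bimodule is a $\cD$-module. The question is then a special case of a conjecture of Kontsevich \cite[Conjecture 5]{K} (see also \cite{BK}): \emph{a smooth closed connected Lagrangian subvariety $L\subset T^*X$ with $H_1(L,\mathbb{Z})=0$ is quantized by a unique holonomic module $M$, and $\Ext^1(M,M)=0$.}

The formal problem is well understood \cite{DS,BGKP}. A proof of a version of the conjecture, covering Lagrangian affine spaces, was announced by Dodd \cite{D}. However, Kanel-Belov and Fedorov \cite{KF} have found Lagrangian affine spaces of every dimension $n\geq2$ with no quantization. It remains to find out which Lagrangians can be quantized, and whether the rest of the conjecture holds. Theorem \ref{thm:main} answers both questions for Lagrangians in $T^*\C^n$ satisfying one condition at infinity. Theorem \ref{thm:many} shows that without this condition there can be infinitely many quantizations.

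The idea of restoring $\hbar$ and then comparing with characteristic $p$ is already in \cite{D}, though we use no result of that paper. The idea of quantizing a Lagrangian by a sheaf on its front comes from real symplectic geometry \cite{T,G}.

\section{Quantization without a formal parameter}

Let $M$ be a holonomic $\cD$-module on a smooth affine variety $X$ of dimension $n$ over a field $K$ of characteristic zero. Both are defined over a finitely generated subring of $K$, and can be reduced along its homomorphisms to $k=\bar{\mathbb{F}}_p$. A statement holds \emph{for almost all $k$} if it holds on a dense open subset of the spectrum of a sufficiently large such ring. When $K=\C(V)$ is a function field we usually reduce only the constants, and get objects over $k(V)$.

The algebra $\cD(X_k)$ is Azumaya of rank $p^{2n}$ over its center $\cO(T^*X_k^{(1)})$, which is locally generated by the $x_i^p$ and $\partial_i^p$ \cite{BMR}; here $(1)$ is the Frobenius twist. The \emph{$p$-support} of $M$ is the support of $M_k$ over the center, with multiplicities divided by $p^n$. It is Lagrangian for almost all $k$ \cite{B}. We say that $M$ \emph{quantizes} $L\subset T^*X$ if its $p$-support is $L_k^{(1)}$, with multiplicity one, for almost all $k$. For example, $\cO_Xe^S$ quantizes the graph of $dS$.

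Until Section \ref{sec:many}, $X=\C^n$ and $L\subset T^*X$ is a smooth closed connected Lagrangian subvariety with $H_1(L,\mathbb{Z})=0$. We suppose that $L\to X$ is finite, of degree $m$. This can always be arranged by a linear symplectic change of coordinates, since a generic Lagrangian $\mathbb{P}^{n-1}$ at infinity misses the closure of $L$.

Choose $S\in\cO(L)$ with $dS=\sum\xi_i\,dx_i$. The \emph{wave front} of $L$ is the hypersurface $W=\{(x,S)\}\subset X\times\C_t$. Its conormal variety is
\[
\Lambda=\{(x,S;\ \sigma(\xi\,dx-dt)):\ (x,\xi)\in L,\ \sigma\in\C\}.
\]
By the \emph{generic line} we mean $x=a+rv$, with indeterminates $a,v$. Near $r=\infty$ the function $S$ has $m$ branches $S_1,\dots,S_m\in\kappa((z))$ over this line, where $r=z^{-d}$ and $\kappa$ is a finite extension of $\C(a,v)$. We call $L$ \emph{separated at infinity} if
\begin{equation}\label{eq:sep}
S_i-S_j\text{ has a pole at }z=0\text{ whenever }i\neq j.
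\end{equation}
This always holds if $m\leq2$. It also holds, in generic linear coordinates, if the closure of $L$ in $\mathbb{P}^{2n}$ meets the hyperplane at infinity generically transversally: the $S_j$ then grow as $r^2$, with distinct leading coefficients.

\begin{thm}\label{thm:main}
Let $L$ be separated at infinity.
\begin{enumerate}
\item $L$ has at most one quantization $M$, and $\Ext^1(M,M)=0$.
\item $L$ has a quantization if and only if there is a perverse sheaf on $X\times\C$ whose characteristic cycle is $[\Lambda]$ plus a multiple of the zero section.
\item If $\cN$ is the regular holonomic module corresponding to such a sheaf, then $M$ is its Laplace transform $\int e^t\cN\,dt=\cN/(\partial_t+1)\cN$.
\end{enumerate}
\end{thm}

A condition on almost all primes thus turns out to be a topological one. As an illustration, let us recover from it the failure of existence discovered in \cite{KF}. Take
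\[
S=x_1^{3/2}(1+x_1x_2),\qquad \xi_1=\tfrac12x_1^{1/2}(3+5x_1x_2),\qquad \xi_2=x_1^{5/2}.
\]
As $x_1^2$ and $3+5x_1x_2$ generate the unit ideal, $L$ is an embedded plane with coordinates $x_1^{1/2},x_2$, and $m=2$. The slice $x_2=1$ of $W$ is the curve $t^2=x_1^3(1+x_1)^2$, with a cusp and a node. Suppose there is a sheaf as in (2), and restrict it to the slice. Since $dx_1$ is non-characteristic, the cohomology of the vertical lines relative to $\operatorname{Re}t\ll0$ is a local system on the whole $x_1$-line. Its generic fibre is the sum $\Phi_1\oplus\Phi_2$ of two lines of vanishing cycles. The natural maps $\Phi_1\rightleftarrows\Phi_2$ factor through the vanishing cycles at the node \cite{GGM}, so they are zero. The decomposition is therefore preserved by braiding, and a loop around the cusp exchanges $\Phi_1$ and $\Phi_2$. But the monodromy is trivial, so there is no such sheaf.

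\section{Exponents and lattices from the $p$-curvature}

In Sections 2--5 we assume \eqref{eq:sep}. Let $K\supset\C$, $\hbar\in K^\times$, and $L/\hbar=\{(x,\xi/\hbar):(x,\xi)\in L\}$. If $M$ quantizes $L/\hbar$ then $M_k$ is finite over $\cO(X_k)$. By generic flatness of $\gr M$, the characteristic variety of $M$ is then the zero section. So $M$ is a \emph{connection}, i.e.\ a free $K[x]$-module with commuting operators $\nabla_i=\partial_i+A_i$.

For any connection $M$ and any reduction, define $\chi_M$ by
\[
\chi_M(x,c,\lambda)^p=\det\Big(\lambda^p-\sum c_i^p(\hbar\nabla_i)^p\Big).
\]
The determinant is a polynomial in the $x_i^p$. Hence $\chi_M$ is a polynomial with coefficients in the perfect closure, and its degree in $x$ is bounded independently of $p$. Let $\chi_L=\prod(\lambda-c\cdot\xi)$, the product being over the sheets of $L$. Then $M$ quantizes $L/\hbar$ iff $\chi_M=\chi_L$ for almost all $k$. As $\chi_L$ is irreducible, a quantization is absolutely simple, and its endomorphisms are scalars.

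Recall that by Turrittin's theorem the restriction of a connection to the generic line is, formally at $r=\infty$ and after ramification, a sum of terms $e^{\varphi}\otimes(\text{regular})$, with $\varphi$ a polynomial in $1/z$ without constant term. The $\varphi$'s, repeated according to the ranks, are the \emph{exponential factors}. A prime will denote $\partial_r$.

\begin{lem}\label{lem:exp}
Let $\varphi_j$ be the exponential factors of a connection. For almost all $k$ the eigenvalues of $\nabla_r^p$ are $(\varphi_j'+O(1/r))^p$. If the $\varphi_j$ are distinct, the projectors $\Pi_j$ of the formal decomposition reduce to the spectral projectors of $\nabla_r^p$.
\end{lem}

\begin{proof}
Truncating Turrittin's gauge transformation, we get a rational basis in which
\[
z\nabla_z=z\partial_z+\operatorname{diag}(z\partial_z\varphi_j)+C,
\]
where $C$ has no pole. The blocks of $C$ between distinct $\varphi_j$ are removed by a gauge transformation $1+O(z)$. It is found by a recursion in which one divides only by the leading coefficients of $z\partial_z(\varphi_i-\varphi_j)$, so it is defined over a finitely generated ring and can be reduced. Each diagonal block is $e^{\varphi_j}$ times a connection with a logarithmic pole. Its $p$-curvature along $z\partial_z$ is therefore $(z\partial_z\varphi_j)^p$ plus a matrix without pole.
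\end{proof}

In particular, the exponential factors of a quantization of $L/\hbar$ are the polar parts of the $S_j/\hbar$. By \eqref{eq:sep} they are distinct.

Now let $K=\C(V)$ for a smooth curve $V$, and let $R$ be the local ring of a point $o\in V$, with uniformizer $\eps$. A \emph{lattice at $o$} is a finitely generated reflexive $R[x]$-submodule $\cM\subset M$ spanning $M$ over $K$. It is the same as a lattice over the discrete valuation ring $O=R[x]_{(\eps)}$. The first half of the next lemma is a variant of an argument of Katz \cite{Ka}.

\begin{lem}\label{lem:lat}
Let $M$ quantize $L/\hbar$, and let $0\neq\mu\in R\cap\hbar R$. There is a lattice $\cM$ at $o$ stable under all $\mu\nabla_i$. If $\mu=\hbar$ vanishes at $o$, then $\cM/\eps\cM$ is a torsion-free $\cO(L)$-module of rank one, with $\xi_i$ acting as $\hbar\nabla_i$.
\end{lem}

\begin{proof}
Let $u$ be a cyclic vector for $\delta=\mu\nabla_i$ over the fraction field of $O$. Let $P$ be the operator of order $m$ killing $u$, scaled to have coefficients in $O$, not all divisible by $\eps$. Then $O\langle\delta\rangle u=O\langle\delta\rangle/O\langle\delta\rangle P$, and the dimension of this module modulo $\eps$ is the order of $P$ modulo $\eps$. The same holds over $k$. There $\delta^p$ is linear and has integral eigenvalues, so the module is finitely generated, hence free of rank $m$. Thus the leading coefficient of $P$ is a unit, and $\delta$ has a stable lattice.

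It follows that $\sum_j\delta^j\cM$ is a lattice for any lattice $\cM$ over $O$. Applying this in turn to the commuting operators $\mu\nabla_i$, we get a common stable lattice.

In the last case the $\hbar\nabla_i$ induce commuting linear operators on $\cM/\eps\cM$, which is torsion-free over $\cO(X)$. Their characteristic polynomial reduces to $\chi_M=\chi_L$ for almost all $k$, so it is $\chi_L$.
\end{proof}

Let us stay in this last case. The restriction of $\cM$ to the generic line is a projective module over a polynomial ring over a discrete valuation ring, so it is free. Choose a basis, and put
\[
B=\kappa[[\eps,z]][1/z].
\]
This is a principal ideal domain, whose units are powers of $z$ times units of $\kappa[[\eps,z]]$.

\begin{lem}\label{lem:proj}
In this basis the projectors $\Pi_j$ have entries in $B$.
\end{lem}

\begin{proof}
The coefficients of the Laurent series $\Pi_j$ lie in $\kappa(V)$, and we have to see that they are regular at $o$. By Lemma \ref{lem:exp}, the reduction of $\Pi_j$ is
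\[
\prod_{i\neq j}\frac{(\hbar\nabla_r)^p-(S_i')^p}{(S_j')^p-(S_i')^p}.
\]
The numerators preserve the lattice and the denominators do not depend on $\eps$. So each coefficient is regular at $o$ in almost all reductions, hence regular.
\end{proof}

\section{The $p$-support cannot move}

Kontsevich's heuristic reason for the condition $H_1=0$ is that $L$ should have no deformations with the same asymptotics. We need a precise form of this.

Consider the affine space of polynomials $\chi(x,c,\lambda)$ that are monic in $\lambda$, homogeneous of degree $m$ in $(c,\lambda)$, and of degree at most $N$ in $x$, for some large $N$. Let $Y$ be the subset given by two conditions:
\begin{enumerate}
\item[(a)] $\chi=\prod_j(\lambda-c\cdot\xi^{(j)})$, where the $\xi^{(j)}$ are distinct closed algebraic 1-forms on $X$;
\item[(b)] $\chi(a+rv,v,S_i')=O\big(r^{-1}\prod_{j\neq i}(S_i'-S_j')\big)$ for each $i$.
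\end{enumerate}
Condition (a) is constructible and (b) is linear. By \eqref{eq:sep}, the differences $S_i'-S_j'$ are larger than $1/r$. Hence (b) holds whenever the roots of $\chi(a+rv,v,\lambda)$ are $S_j'+O(1/r)$.

\begin{lem}\label{lem:iso}
$\chi_L$ is an isolated point of $Y$.
\end{lem}

\begin{proof}
Otherwise there is a formal curve $\chi=\chi_L+\eps^e\chi_1+\dots$, with $\chi_1\neq0$, whose generic point is in $Y$. The sheets of $L$ are distinct, so by Hensel's lemma
\[
\xi^{(j)}=dS_j+\eps^e\eta_j+\dots,
\]
where the $\eta_j$ are the branches of a closed rational 1-form $\eta$ on $L$. We have
\begin{equation}\label{eq:var}
\chi_1(x,c,c\cdot dS_i)=-(c\cdot\eta_i)\prod_{j\neq i}c\cdot(dS_i-dS_j).
\end{equation}

Let us show that $\eta$ is regular. Let $A$ be the integral closure of $\C[[\eps]][x]$ in the ring of rational functions on the Lagrangian defined by $\chi$. It contains the $\xi_i$, and it is \'etale over the generic point of $\eps=0$. As $A$ is reflexive, all $A/\eps^jA$ are torsion-free over $\cO(X)$. Thus $A/\eps A$ is a finite birational extension of $\cO(L)$, and so it equals $\cO(L)$. The ideal $I$ of $L$ maps into $\eps^eA$, since it does so generically. The induced map
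\[
I/I^2\to\eps^eA/\eps^{e+1}A=\cO(L)
\]
is a regular normal vector field, and the symplectic form identifies it with $\pm\eta$.

Since $H^1(L,\C)=0$, we have $\eta=df$ with $f\in\cO(L)$. Condition (b) holds for $\chi_1$, so \eqref{eq:var} gives $f'=O(1/r)$ on every branch. Therefore $f$ is bounded over the generic line. The coefficients of its characteristic polynomial over $\cO(X)$ are then constant, and so is $f$. Thus $\eta=0$ and $\chi_1=0$, a contradiction.
\end{proof}

\begin{prop}\label{pro:const}
Let $V$ be an irreducible variety, $o\in V$, and $0\neq\hbar\in\cO(V)$. Let $M$ be a connection of rank $m$ over $\C(V)$ whose exponential factors are the polar parts of the $S_j/\hbar$. Suppose that, for almost all $k$, $\chi_M^p$ is regular at $o$ and takes there the value $\chi_L^p$. Then $M$ quantizes $L/\hbar$.
\end{prop}

\begin{proof}
As $Y$ is constructible, $\chi_L$ is isolated in $Y_k$ for almost all $k$. Also $V_k$ is irreducible. The generic value of $\chi_M$ satisfies (b) by Lemma \ref{lem:exp}. It satisfies (a) because the $p$-support is Lagrangian and the sheets are distinct at $o$. So it is a point of $Y_k$ specializing to $\chi_L$, and it must be $\chi_L$.
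\end{proof}

\section{Restoring $\hbar$: uniqueness and rigidity}

We first prove uniqueness and rigidity for a transcendental $\hbar$, where the limit $\hbar\to0$ is available. We need some facts about line bundles.

\begin{lem}\label{lem:pic}
For almost all $k$, units on $L_k$ are constant, $\operatorname{Pic}L_k$ has no $p$-torsion, and a line bundle on $L_{k[[\eps]]}$ that is trivial modulo $\eps$ is trivial. A line bundle on $L$ whose reductions are almost all $p$-th powers is trivial.
\end{lem}

\begin{proof}
Let $\bar L$ be a normal crossing compactification, with boundary $D$. Since $H^1(L,\C)=0$, Hodge theory gives $H^0(\bar L,\Omega^1(\log D))=H^1(\bar L,\cO)=0$. The same then holds for almost all $k$.

If the divisor of a rational function $f$ on $L_k$ is divisible by $p$, then $df/f$ is a logarithmic form. So $df=0$ and $f$ is a $p$-th power. This gives the second claim. It also gives the first, since the units modulo constants form a lattice. For the third, extend the bundle to $\bar L_{k[[\eps]]}$ and twist it by a boundary divisor to make it trivial on $\bar L_k$. It is then trivial by $H^1(\bar L_k,\cO)=0$ and Grothendieck's existence theorem.

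For the last claim, extend the bundle to $\bar L$. Its Chern class in $H^1(\bar L,\Omega^1(\log D))$ vanishes in almost all reductions, hence vanishes. So its class in $H^1(\bar L,\Omega^1)$ is a combination of components of $D$. As $H^1(\bar L,\cO)=0$, the bundle is torsion on $L$, and $H_1(L,\mathbb{Z})=0$ makes it trivial.
\end{proof}

\begin{prop}\label{pro:uniq}
If $\hbar\in K$ is transcendental over $\C$, any two quantizations $M,M'$ of $L/\hbar$ over $K$ are isomorphic.
\end{prop}

\begin{proof}
It is enough to find a non-zero horizontal map $M\to M'$. For maps of a given degree this is a system of linear equations. We may therefore replace $K$ by a finitely generated subfield, and enlarge the field of constants. Identifying the new constants with $\C$ over the field of definition of $L$, we may suppose that $K=\C(V)$ for a smooth projective curve $V$, with $\hbar$ non-constant. It also suffices to find, for almost all $k$, a non-zero horizontal map of degree bounded independently of $k$.

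Let $o$ be a zero of $\hbar$ and let $\cM,\cM'$ be lattices as in Lemma \ref{lem:lat}. The double duals $\cL,\cL'$ of $\cM/\eps\cM$ and $\cM'/\eps\cM'$ are line bundles on $L$.

Reduce the lattices to $k$ and extend scalars to $k[[\eps]]$. They remain reflexive. The elements $x_i^p$, $(\hbar\nabla_i)^p$ make them modules over $Z=\cO(L^{(1)}_{k[[\eps]]})$. The $Z$-module $\cH$ of horizontal maps $\cM_k\to\cM_k'$ is reflexive. After inverting $\eps$, both lattices become splitting bundles of the same Azumaya algebra. So $\cH$ has rank one, hence is invertible, and the evaluation map
\[
\cH\otimes_Z\cM_k\to\cM_k'
\]
is bijective away from $\eps=0$. A local generator of $\cH$ is non-zero modulo $\eps$, so it induces an isomorphism of the generic fibres of $\cL_k$ and $\cL_k'$. The evaluation map is thus bijective in codimension one, and hence everywhere.

Modulo $\eps$ this says that $\cL_k'\otimes\cL_k^{-1}$ is the Frobenius pull-back of $\cH/\eps\cH$, which is a $p$-th power. By Lemma \ref{lem:pic} there is an isomorphism $g_0:\cL\to\cL'$ in characteristic zero. The same lemma then shows that $\cH$ is trivial, and that it has a generator $g$ equal to $g_0$ modulo $\eps$.

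It remains to bound the degree of $g$, which we can do on the generic line. Use the bases of Lemma \ref{lem:proj}, and let $N$ bound the pole orders in $z$ of $g_0$, $\Pi_j$ and $\Pi_j'$ (here the prime refers to $M'$). Over $B_k=\kappa_k[[\eps,z]][1/z]$ write
\[
\Pi_j=e_jf_j,\qquad \Pi_j'=e_j'f_j',
\]
with columns $e_j,e_j'$ of order exactly $0$ in $z$, and rows $f_j,f_j'$. The rows have poles of order at most $N$. As $g$ is invertible and intertwines the spectral projectors,
\[
g=\sum_ju_j\,e_j'f_j,\qquad u_j=f_j'\,g\,e_j\in B_k^\times .
\]
A unit of $B_k$ has the same order in $z$ as its reduction modulo $\eps$. Modulo $\eps$ the pole of $u_j$ has order at most $2N$. So the pole of $g$ has order at most $3N$.
\end{proof}

Let $G$ be a quantization of $L/\hbar$ over $\C(\hbar)$, and $\cM$ its lattice at $\hbar=0$. Let $\mathbb{E}$ be the Galois closure of $\C(L)$ over $\C(X)$. The eigenvalues $dS_j$ of $\hbar\nabla$ modulo $\hbar$ are distinct. So a recursion as in Lemma \ref{lem:exp} splits $\cM\otimes\mathbb{E}[[\hbar]]$ into summands of rank one, on which
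\begin{equation}\label{eq:wkb}
\nabla=d+\hbar^{-1}dS_j+\omega_j,\qquad \omega_j=O(1).
\end{equation}
There are no non-zero horizontal maps between different summands.

\begin{prop}\label{pro:rigid}
$H^1_{dR}(X,\End G)=0$.
\end{prop}

\begin{proof}
If $u$ is in the ideal of $L$ and $\hat u$ is a lift of it to a polynomial in $x$ and $\hbar\nabla$, then $\hat u/\hbar$ acts on $\cM$. Modulo $\hbar$ it satisfies the Leibniz rule along the Hamiltonian vector field of $u$. These vector fields span $TL$, so $\cM/\hbar\cM$ is a line bundle on $L$. Hence $\cM$ is projective, and so free.

Consider the complex $C=(\End\cM\otimes\Omega^\bullet_X,\hbar\nabla)$. Modulo $\hbar$ it is the Koszul complex computing $\Ext_{T^*X}(\cM/\hbar\cM,\cM/\hbar\cM)$, so
\[
H^\bullet(C/\hbar C)=\Omega^\bullet(L).
\]
The Bockstein map is the de Rham differential, as one sees at the generic point from \eqref{eq:wkb}.

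Let $\gamma\in C^1$ be a cocycle. Its class modulo $\hbar$ is a closed form, hence is $df$ for some $f\in\cO(L)$. Lifting $f$ to $C^0$, we get $\gamma=\nabla\eta_0+\hbar\gamma_1$ with $\eta_0\in C^0$ and a cocycle $\gamma_1\in C^1$. By iteration, $\gamma=\nabla\eta$ for a series $\eta=\sum\hbar^j\eta_j$ of polynomial matrices. We shall show that their degrees are bounded. The equation $\gamma=\nabla\eta$ is then a finite linear system solvable over $\C((\hbar))$, and hence over $\C(\hbar)$.

Restrict to the generic line, and use Lemma \ref{lem:proj} (with $\eps=\hbar$) to choose a basis over $B$ adapted to the $\Pi_j$. In this basis $\hbar z\nabla_z$ is diagonal, with entries
\[
\hbar z\partial_z+z\partial_zS_j+\hbar b_j .
\]
Here $b_j\in B$ by Lemma \ref{lem:lat}, and $b_j$ has no pole in $z$ because the exponential factor is $S_j/\hbar$. The entries of $\eta$ lie in $\kappa((z))[[\hbar]]$. With $\gamma_{ij}\in B$ the entries of $\gamma(z\partial_z)$, they satisfy
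\[
z\partial_z\eta_{ii}=\gamma_{ii},\qquad
\big(z\partial_z(S_i-S_j)+\hbar(z\partial_z+b_i-b_j)\big)\eta_{ij}=\hbar\gamma_{ij}.
\]
Let $N\geq0$ bound the poles of the $\gamma_{ij}$. The first equation shows that the poles of $\eta_{ii}$ have order at most $N$. The second shows the same for $\eta_{ij}$, by \eqref{eq:sep} and induction on the power of $\hbar$. The change of basis is over $B$, so the degrees of the $\eta_j$ are bounded.
\end{proof}

To pass from $\hbar=1$ to a transcendental $\hbar$ we rescale the irregular part of a connection, keeping its Stokes data fixed. We use the following results. By \cite{Ke,Mo}, any connection $M$ on $X$ has a good lattice on some projective normal crossing compactification $\bar X$. By \cite[\S\S4.4--4.5]{Mo}, this lattice extends to a holomorphic family of good lattices on $\bar X$, parametrized by $T$ near $1$, whose irregular values are those of $M$ multiplied by $T$. Morphisms between connections with the same good set of irregular values extend uniquely to these families.

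Complete at $T=1$, apply Grothendieck's existence theorem and restrict to $X$. We get a connection $\tilde M$ on a projective, hence free, module over $\C[[T-1]][x]$. Its fibre at $T=1$ is $M$, and its exponential factors are $T$ times those of $M$. From now on $\hbar=1/T$.

Suppose that $M$ quantizes $L$. The connection matrices of $\tilde M$ are defined over a finitely generated subalgebra $\cO(V)\subset\C[[T-1]]$ containing $T^{\pm1}$, and evaluation at $T=1$ is a point $o\in V$. By Proposition \ref{pro:const}, $\tilde M$ quantizes $L/\hbar$ over $\C(V)$, and so over $K=\C((T-1))$.

Specializing to a general curve in $V$, we get a quantization over a finite Galois extension of $\C(\hbar)$. By Proposition \ref{pro:uniq} it is isomorphic to its conjugates, and the isomorphisms are unique up to scalars. The obstruction to descent lies in the Brauer group of $\C(\hbar)$, which is zero by Tsen's theorem. Thus \emph{if $L$ has a quantization $M$, then $L/\hbar$ has a quantization $G$ over $\C(\hbar)$, and $G_K\cong\tilde M_K$.}

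Part (1) of Theorem \ref{thm:main} now follows. If $M'$ is another quantization then $\tilde M_K\cong\tilde M_K'$. Multiplying the isomorphism by a suitable power of $T-1$ and setting $T=1$, we get a non-zero map $M\to M'$, which is an isomorphism by simplicity.

Next let $E$ be an extension of $M$ by $M$. Then $\tilde E$ is an extension of $\tilde M$ by $\tilde M$, and it splits over $K$ by Proposition \ref{pro:rigid}. The horizontal endomorphisms of $\tilde E$ therefore form a saturated $\C[[T-1]]$-module of rank 4, so $\dim\End E\geq4$. A non-split extension would have $\dim\End E=2$. Hence $\Ext^1(M,M)=0$.

\section{Quantizations as Laplace transforms}

We identify differential operators in $t$ and in $T$ by
\[
T=-\partial_t,\qquad \partial_T=t,
\]
so that $\delta(t-S)$ corresponds to $e^{TS}$. The order filtration always refers to the variables $(x,t)$, and $\sigma$ is the symbol of $T$.

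\emph{From a quantization to a sheaf.} Let $G$ be as above, with connection matrix $A$ and lattice $\cM$ at $\hbar=0$. The form $\partial_TA$ is a cocycle. By Proposition \ref{pro:rigid} it is exact, which means that $G$ has an operator $\nabla_T$ commuting with the $\nabla_i$.

This operator preserves the summands \eqref{eq:wkb}, and acts on them as $\partial_T+b_j$ with $db_j=dS_j+\partial_T\omega_j$. So $b_j=S_j+q_0(T)+O(\hbar)$ for a polynomial $q_0$, which is the same for all $j$ by Galois symmetry. Subtract $q_0$ from $\nabla_T$. Now $\nabla_T$ preserves $\cM$, and acts on $\cM/\hbar\cM$ as multiplication by $S$.

By Lemma \ref{lem:lat} with $\mu=1$, there is a lattice stable under the $\nabla_i$ at each finite value of $T$. For all but finitely many values we take the span of a fixed basis. Together with $\cM$ these lattices define a coherent sheaf $\cF$ on $X\times\mathbb{P}^1$. Let $\cF_j\subset G$ be the module of global sections of $\cF(j\infty)$. Both $T$ and $\nabla_i$ map $\cF_j$ to $\cF_{j+1}$. By Serre's theorems there is a $j_0$ such that, for $j\geq j_0$, we have $\cF_{j+1}=\cF_j+T\cF_j$ and $\cF_j$ maps onto $T^j\cM/T^{j-1}\cM$. Put
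\[
F_j\cN=\sum_{e\geq0}\nabla_T^e\cF_j\quad(j\geq j_0),\qquad \cN=\bigcup_jF_j\cN\subset G.
\]
This is a $\cD$-module on $X\times\C_t$ with a good filtration, and $\gr\cN$ is finitely generated already over $\cO(X)[t,\sigma]$. So the part of its characteristic variety where $\sigma=0$ lies in the zero section.

The map $\gr_j\cN\to T^j\cM/T^{j-1}\cM$ is onto. Suppose that $u\in F_j\cN$ lies in $T^{j-1}\cM$. There is a monic polynomial $q(T)$, of some degree $e\geq1$, such that $qu$ lies in all the lattices at finite points. Then $qu\in\cF_{j+e-1}$, and so $\sigma^e$ kills the class of $u$. Therefore
\[
(\gr\cN)[1/\sigma]\cong(\cM/\hbar\cM)[\sigma^{\pm1}],
\]
and the cycle of this module is $[\Lambda]$. Thus $\cN$ is holonomic, with characteristic cycle $[\Lambda]$ plus a multiple of the zero section. Its de Rham complex is a perverse sheaf with the same characteristic cycle \cite{KS}.

\emph{From a sheaf to a quantization.} Conversely, let $\cN$ be regular holonomic with such a characteristic cycle. Since $L\to X$ is finite, $\cN$ is finitely generated over $\cO(X)[t]\langle\partial_t\rangle$.

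The front $W$ has an equation monic in $t$, so $\cN$ is a regular connection near $X\times\{\infty\}$. It has there a coherent extension stable under $\theta=t\partial_t$ \cite{De}. Hence each $u\in\cN$ is killed by an operator
\[
q\,\theta^e+\sum_{j<e}q_j\theta^j,
\]
with $q,q_j\in\cO(X)[t]$, $q$ monic in $t$ and $\deg_tq_j\leq\deg_tq$. As a differential operator in $T$, it has leading coefficient $\pm T^e$. So $G=\cN[1/T]$ is finitely generated over $\cO(X)[T^{\pm1}]$, i.e.\ it is a vector bundle with a flat connection on $X\times\C^\times$.

We use two facts about the Laplace transform of regular holonomic modules. In one variable, the rank of the transform is the total number of vanishing cycles \cite{Ma}. So $G$ has rank $m$. For a family of such modules depending on $r$, and regular in $(r,t)$, the non-zero exponential factors of $\int e^{Tt}\cN\,dt$ at $r=\infty$ are the polar parts of $Tt(r)$. Here $t(r)$ runs over the unbounded branches of the singular locus, each counted with its multiplicity in the characteristic cycle \cite{R}. Restriction to a line in $X$ is non-characteristic for $\cN$. So the exponential factors of $G$ are the polar parts of the $S_j/\hbar$.

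Choose a good filtration of $\cN$ and put $\cM=\bigcup_j\hbar^jF_j\cN\subset G$. It is stable under $\hbar$ and $\hbar\nabla_i$. The quotient $\cM/\hbar\cM$ is the degree zero part of $(\gr\cN)[1/\sigma]$, a module on $T^*X$ with cycle $[L]$. Over the discrete valuation ring $\C[x,\hbar]_{(\hbar)}$ the module $\cM$ thus becomes torsion-free of rank $m$, with reduction of dimension $m$. Such a module is free.

It follows that $\chi_G^p$ is regular at $\hbar=0$, with value $\chi_L^p$. By Proposition \ref{pro:const}, $\chi_G=\chi_L$ identically in $\hbar$, for almost all $k$. In particular the fibre $\cN/(T-1)\cN$ of $G$ at $T=1$ quantizes $L$. This completes the proof of Theorem \ref{thm:main}.

\section{A plane with infinitely many quantizations; Open ends}\label{sec:many}

\begin{thm}\label{thm:many}
Let $X$ be the complement of a smooth conic in $\mathbb{P}^2$. There is a closed Lagrangian subvariety $L\cong\C^2$ of $T^*X$ with infinitely many pairwise non-isomorphic quantizations $M$, all with $\Ext^1(M,M)\neq0$. The same holds for some $L\cong\C^n$ in $T^*\C^n$, for every $n\geq5$.
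\end{thm}

\begin{proof}
View $X$ as the space of unordered pairs $\{y_1,y_2\}$ of distinct points of $\mathbb{P}^1$. The ordered pairs with $y_1\neq\infty$ form a plane $U$, with coordinates $y_1$ and $w=1/(y_1-y_2)$. The map $U\to X$ is \'etale, so the form $dy_1$ gives a Lagrangian immersion $U\to T^*X$. Let $L$ be its image. On the double cover of $X$ by ordered pairs, $L$ pulls back to the graphs of $dy_1$ and $dy_2$, which are closed and disjoint. So $L$ is a closed embedded plane.

Let $X^\circ\subset X$ be the set of pairs of finite points, and put $s=(y_1+y_2)/2$, $\vartheta=(y_1-y_2)/2$. For $\nu\in\C$ the system
\begin{equation}\label{eq:bessel}
\partial_su=u,\qquad \partial_\vartheta^2u=\Big(1+\frac{\nu(\nu+1)}{\vartheta^2}\Big)u
\end{equation}
is invariant under $\vartheta\mapsto-\vartheta$. It defines a connection of rank 2 on $X^\circ$.

Let $\nu$ be rational. Then $\nabla_s^p=1$, the trace of $\nabla_\vartheta^p$ is zero, and its determinant is an even Laurent polynomial in $\vartheta^p$. By Lemma \ref{lem:exp} the determinant tends to $-1$ at infinity. The point $\vartheta=0$ is regular singular, with exponents $-\nu,\nu+1\in\mathbb{F}_p$, so $\vartheta^p\nabla_\vartheta^p$ is regular and nilpotent there. The determinant is therefore $-1$. So the $p$-support consists of the graphs of $ds\pm d\vartheta$, i.e.\ it is the part of $L$ over $X^\circ$.

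The substitution $u=e^{y_1}\phi(w)$ turns \eqref{eq:bessel} into $P\phi=0$, where
\[
P=\partial_ww^2\partial_w-\partial_w-\nu(\nu+1).
\]
So the module $\cO e^{y_1}\boxtimes\cD/\cD P$ on $U$ extends our connection across $w=0$. The $p$-support of $\cD/\cD P$ is a plane curve of degree at most $\deg P=4$ \cite[\S3.2]{K}. Over $w\neq0$ we have found it to be $\xi(w^2\xi-1)=0$. This already has degree 4, so there is no other component.

The line $w=0$ maps isomorphically onto $X\setminus X^\circ$. The two modules therefore glue, by Nisnevich descent, to a holonomic module $M_\nu$ on $X$, and $M_\nu$ quantizes $L$.

The monodromy of \eqref{eq:bessel} around $\vartheta=0$ has eigenvalues $e^{\pm2\pi i\nu}$. So the $M_\nu$ with rational $0<\nu<1/2$ are pairwise non-isomorphic. Repeating the construction with $\nu+\eps$, where $\eps^2=0$, we get an extension of $M_\nu$ by itself. It is not split, because its monodromy is not semisimple.

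Finally, $X$ is the variety of symmetric idempotent $3\times3$ matrices of trace one, so it is a closed subvariety of $\C^n$ for $n\geq5$. The direct image of $M_\nu$ quantizes the preimage of $L$ under $T^*\C^n|_X\to T^*X$ \cite[\S3.1]{K}. This preimage is an affine bundle over $\C^2$, hence an affine space. By Kashiwara's equivalence the direct image preserves $\Hom$ and $\Ext^1$.
\end{proof}

This contradicts the uniqueness and rigidity statements of \cite{D}. It also shows that \eqref{eq:sep} cannot be dropped from part (1) of Theorem \ref{thm:main}. One sees what goes wrong: the two branches $y_1,y_2$ of $S$ come together along the conic, and the exponent $\nu$ there is invisible modulo $p$.

We have not decided whether the existence criterion in part (2) holds without \eqref{eq:sep}. Both directions of our proof use Lemma \ref{lem:iso}. Nor have we verified \eqref{eq:sep}, or the criterion, for graphs of general polynomial symplectomorphisms.

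Kontsevich expects the quantizations to be of exponential motivic origin. For $L$ separated at infinity, part (3) reduces this to a question with no exponentials in it: whether the perverse sheaf on the wave front can be chosen of geometric origin. We leave this question open.

\end{document}
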